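\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sln}{\mathfrak{sl}_N}
\newcommand{\hC}{\widehat C}
\newcommand{\B}{\mathcal B}
\newcommand{\St}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\eps}{\varepsilon}

\title{$\sln$-foams and the complexity of link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
I prove that computing rational $\sln$ link homology is PSPACE-complete for every $N\ge2$. This holds already for knots of bounded bridge number, whose $\sln$ polynomials can be computed in polynomial time. The Rasmussen invariant of such knots is PSPACE-complete too, over every prime field. So is the Khovanov homology of closed positive braids on a fixed number of strands, which refutes a conjecture of Przytycki and Silvero unless $\mathrm{P}=\mathrm{PSPACE}$. The same method shows that the smooth slice genus of a knot is NP-hard.
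\end{abstract}

\section{Introduction}

In this paper I determine the computational complexity of $\sln$ link homology and of the Rasmussen invariant. Foams give these homologies a finite combinatorial definition. For $N=3$ this goes back to \cite{Kh,MV}. Mackaay's foamation 2-functors \cite{Ma} tied $\mathfrak{sl}_3$-foams to the Khovanov--Lauda 2-category. The extension to all $N$ which he conjectured \cite{QR}, and the evaluation formula of \cite{RW}, give an integral foam calculus for every $N$. One might hope that so much structure makes the homology as computable as the polynomial it categorifies, at least for braids on a fixed number of strands, where the polynomial comes from a product of matrices of fixed size \cite{MS}. Przytycki and Silvero \cite{PS} conjectured this for Khovanov homology.

In fact these invariants are as hard as any problem that can be solved in polynomial space. There is an absolute constant $m$ for which the following hold.
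\begin{enumerate}[i)]
\item For every $N\ge2$, computing the rational $\sln$ homology of a knot is PSPACE-complete, even for plat closures of $m$-strand braids. It is PSPACE-hard over every field. For $N=2$ the same holds for ordinary closures of positive $m$-strand braids (Theorem~\ref{thm:hom}).
\item The Rasmussen invariant, over any prime field, is PSPACE-complete, even for plat closures of $m$-strand braids (Theorem~\ref{thm:s}).
\end{enumerate}
Over a prime field, the conjecture of \cite{PS} is therefore equivalent to $\mathrm{P}=\mathrm{PSPACE}$. The Jones polynomial can be computed with a $\#\mathrm{P}$ oracle. So even free access to Jones polynomials gives no polynomial-time algorithm for Khovanov homology or for the Rasmussen invariant, unless $\mathrm{P}^{\#\mathrm{P}}=\mathrm{PSPACE}$. Without a bound on the number of strands, the construction also shows that the smooth slice genus of a knot, and each of its lower bounds from $\sln$ homology, is NP-hard (Theorem~\ref{thm:genus}).

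The strongest earlier lower bound I know of is $\#\mathrm{P}$-hardness of the homology of unrestricted diagrams, inherited from the polynomial \cite{JVW}; see \cite{SRZLL} for approximate versions. That argument says nothing about bounded braids or about the Rasmussen invariant. In the other direction, Kelom\"aki and Sch\"utz \cite{KS} give a polynomial-time algorithm for closed 3-braids. For links with many components, the 4-ball Euler characteristic is NP-hard \cite{MRST}. Outside knot theory, PSPACE-completeness is known for the homology of clique complexes \cite{Ru}.

The main tool is a triple crossing in the sense of Adams \cite{Ad}, which I call a {\em switch}. Its foam complex ends in degree zero, like that of a positive crossing, but it ends in two resolutions instead of one. A diagram built from switches has exponentially many ``Seifert states''. One of its homology groups counts the connected components of a graph formed by the states with the most circles, and this graph can simulate a computation. The formula for the slice genus extends Rasmussen's formula for positive knots \cite{Ra}, and the use of an extreme quantum degree is in the spirit of \cite{GMS}. The computational input is a theorem of Wrochna \cite{Wr}, and the planar gadgets follow ideas of Hearn and Demaine \cite{HD} and van der Zanden \cite{Za}.

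Several things are left open. For $N\ge3$ I prove the upper bound only over $\Q$, and I do not treat coherently oriented closed braids. For the analogues of the Rasmussen invariant with $N\ge3$ I prove only NP-hardness, although I conjecture that they are PSPACE-complete as well. I have not tried to estimate $m$.

\section{The foam complex}\label{sec:foam}

This section collects the properties of the universal $\sln$ complex that we need. Proofs can be found in \cite{BN1} for $N=2$, in \cite{MV} for $N=3$ and in \cite{QR,RW,ETW} in general. Fix $N\ge2$ and a field $\F$. Put
$$R=\F[a_1,\dots,a_N],\qquad f=x^N+a_1x^{N-1}+\dots+a_N,\qquad A=R[x]/(f),$$
with $\deg x=2$ and $\deg a_i=2i$. For $N=3$ the $a_i$ are, up to sign, the parameters $a,b,c$ of \cite{Ma,MV}. We write $\{k\}$ for an upward shift of degree by $k$.

\begin{enumerate}[(F1)]
\item An oriented tangle diagram $T$ has a bounded complex $\br T$ of webs and foams. Gluing tangles corresponds to tensoring complexes, and Reidemeister moves give homotopy equivalences. A positive crossing has its wide resolution in homological degree $-1$ and its oriented resolution, shifted by $\{N-1\}$, in homological degree $0$. A negative crossing has its oriented resolution, shifted by $\{1-N\}$, in homological degree $0$ and its wide resolution in homological degree $1$.
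\item A link diagram $D$ gives a complex $C(D)$ of finitely generated free graded $R$-modules. A union of $k$ circles gives $A^{\otimes k}$, with $1\otimes\dots\otimes1$ in degree $k(1-N)$. Setting all $a_i=0$ and taking homology gives the $\sln$ homology $H_N^{i,j}(D;\F)$. For an unlink, or a Hopf link together with split unknots, $H_N^{0,*}$ is a shifted tensor power of $\F[x]/(x^N)$.
\item A dot on an edge of $D$ defines a chain map $x$ with $f(x)=0$. These maps commute with each other, and with the maps induced by foams in any disc which does not contain the whole edge. The dots on consecutive edges of a strand are homotopic. If $x,x'$ are the dots on the two edges entering a wide resolution, then $(f(x)-f(x'))/(x-x')$ acts on it as zero.
\end{enumerate}

We also specialize the $a_i$ so that $f$ has $N$ distinct roots in $\F$, and call such an $f$ {\em separable}. The complex is then filtered. The {\em level} of an element is the largest degree of a homogeneous basis vector occurring in it, and the differential does not raise levels. For a knot $K$, the homology lies in homological degree zero. Define $s_f(K)$ by saying that the least level of a cocycle which is not a coboundary equals
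$$(N-1)(2s_f(K)-1).$$
Over $\mathbb C$ we have $s_f(K)\le g_4(K)$, where $g_4$ is the smooth slice genus. For $f=x^N-1$ this is, up to sign conventions, the $\sln$ concordance homomorphism of Lobb and Wu; see \cite{Lo,Wu} and \cite[Theorems 1.1 and 1.3]{LL}. For $f=x^2-x$, the number $2s_f$ is the Rasmussen invariant $s^{\F}$ \cite{Ra,MTV}.

For $N=2$ we use Bar-Natan's cobordisms, so a wide resolution is an unoriented smoothing. The dot in (F3) then means multiplication by $x$ or by $-a_1-x$, according to the checkerboard colour to the left of the edge. With our conventions $H_2$ is dual to Khovanov homology.

\begin{lem}\label{lem:upper}
The numbers $\dim H_N^{i,j}(D;\Q)$ can be computed in polynomial space. So can $\dim H_2^{i,j}(D;\F)$ and $s^{\F}$, for any prime field $\F$.
\end{lem}
\begin{proof}
The rank of a matrix over a prime field can be computed in polylogarithmic space, because the problem lies in uniform NC \cite{Mu}. Polynomial space therefore suffices for a matrix of exponential size whose entries are computable in polynomial time. For $N=2$, the differentials and their restrictions to filtration levels are such matrices, and the numbers we want are determined by their ranks and those of their submatrices.

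Over $\Q$, foam homology agrees with the homology of \cite{KR}; see \cite{QR}. For $n$ crossings the latter is $H(H(M,d_0),d_1)$, where $M$ is free of rank $2^{O(n)}$ over a polynomial ring in $O(n)$ variables, and $d_0,d_1$ are given by explicit local formulas. Only degrees of size $O(n)$ matter, and the corresponding parts of $M$ have dimension $2^{O(n)}$. The rank of the map induced by $d_1$ is the rank of a block matrix $\left(\begin{smallmatrix}d_0&0\\ d_1&d_0\end{smallmatrix}\right)$ minus the ranks of its two diagonal blocks.
\end{proof}

\section{Switches}\label{sec:switch}

\subsection{The complex of a switch}

Let $\tau_i$ be the braid generator which is a positive crossing when its two strands are oppositely oriented. Let $E_i$ be the cup-cap diagram on the same two strands.

\begin{defn}
The {\em switch} is the tangle $T=\tau_1\tau_2\tau_1$, with its three strands oriented alternately. Its {\em positions} are the five crossingless tangles with the same boundary. We regard them as the cells of a bigon $\B$: the vertices are $E_1E_2$ and $E_2E_1$, the edges are $E_1$ and $E_2$, and the 2-cell is the identity tangle.
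\end{defn}

\noindent The first and third crossings of $T$ are positive and the second is negative.

\begin{lem}\label{lem:switch}
\begin{enumerate}[i)]
\item $\br T$ is homotopy equivalent to a complex in homological degrees $-2,-1,0$ whose last term is $(E_1E_2\oplus E_2E_1)\{N-1\}$. The inclusions of these two summands correspond to the inclusions of the subcomplexes $U_1,U_2\subset\br T$ in which the first, respectively third, crossing has its oriented resolution.
\item For $N=2$ this complex can be taken to be
$$1\{3\}\longrightarrow (E_1\oplus E_2)\{2\}\longrightarrow(E_1E_2\oplus E_2E_1)\{1\}.$$
All its entries are saddles, with the signs of the cellular chain complex of $\B$. The mirror image of $T$ has the dual complex, in which a position of dimension $k$ has homological degree $k$ and shift $\{-1-k\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Up to the shift $\{N-1\}$, the subcomplexes $U_1$ and $U_2$ are the complexes of $E_1\tau_2\tau_1$ and $\tau_1\tau_2E_1$. By the second Reidemeister move they are equivalent to $E_1E_2$ and $E_2E_1$, in homological degree zero. Their intersection is a shift of $\br{E_1\tau_2E_1}$. By the first Reidemeister move it is equivalent to a single web in homological degree zero. The sequence
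$$0\to U_1\cap U_2\to U_1\oplus U_2\to U_1+U_2\to0$$
splits in each degree. Hence $U_1+U_2$ is equivalent to a complex in degrees $-1,0$ with the required last term. In $\br T/(U_1+U_2)$ both positive crossings are wide, so this quotient lies in degrees $-2,-1$. Since $\br T$ is a degreewise split extension of the quotient by $U_1+U_2$, part i) follows.

Part ii) is Bar-Natan's computation for the third Reidemeister move \cite{BN2}. In the cube of resolutions, $E_1E_1$ is a sum of two copies of $E_1$. Gaussian elimination cancels one copy against $E_1E_2E_1$ and the other against one of the two terms $E_1$ in homological degree $-1$. The remaining entries are saddles up to sign. After changing signs of summands, $d^2=0$ forces the signs to be those of $\B$.
\end{proof}

\subsection{Switch diagrams}

\begin{defn}
A {\em switch diagram} is an oriented link diagram $D$ containing $b$ disjoint switches, whose $p$ other crossings are all positive. A {\em state} $c$ puts each switch in one of its two positions of dimension zero and gives the other crossings their oriented resolutions. Let $|c|$ be the resulting number of circles. Call $c$ {\em maximal} if $|c|$ is as large as possible, and put
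$$j(D)=(N-1)\bigl(b+p-\max_c|c|\bigr).$$
The graph $\St(D)$ has the maximal states as vertices. Two are adjacent if they differ at exactly one switch.
\end{defn}

Apply Lemma~\ref{lem:switch} to each switch. This gives a complex $\hC(D)\simeq C(D)$ in non-positive homological degrees, with
$$\hC^0(D)=\bigoplus_c A^{\otimes|c|}\{(N-1)(b+p)\}.$$
Let $1_c$ be the element $1\otimes\dots\otimes1$ of the summand of $c$. The lowest degree in $\hC^0(D)$ is $j(D)$, and the $1_c$ with $c$ maximal form a basis in that degree.

Let $f$ be separable and let $\alpha$ be one of its roots. Write $\hC_\alpha(D)$ for the direct summand on which the dot acts by $\alpha$ on every edge not contained in a switch.

\begin{lem}\label{lem:eps}
The homology of $\hC_\alpha(D)$ is $\F$, in homological degree zero. Let $\eps\colon\hC^0(D)\to\F$ be the projection to it.
\begin{enumerate}[i)]
\item $\eps(1_c)\ne0$ for every state $c$.
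\item Let $\U$ be a union of components of $\St(D)$. On elements of level at most $j(D)$ put
$$\eps^{\U}\Bigl(\sum_c\lambda_c1_c\Bigr)=\sum_{c\in\U}\lambda_c\,\eps(1_c).$$
Then $\eps^{\U}(dy)=0$ for every $y\in\hC^{-1}(D)$ of level at most $j(D)$.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion is the usual argument of Lee and Gornik \cite{Go}. Split $C(D)$ into simultaneous eigenspaces of all dots. If consecutive edges of a strand have different eigenvalues, the summand is contractible, because the difference of their dots is both invertible and null-homotopic. So $\hC_\alpha(D)$ is equivalent to the summand with eigenvalue $\alpha$ everywhere. Since $f'(\alpha)\ne0$, wide resolutions contribute nothing to this summand, by (F3). What remains is one copy of $\F$ in the oriented resolution.

The same argument applies to the subcomplex obtained by taking $U_1$ or $U_2$ at each switch, as prescribed by $c$. This subcomplex contains the oriented resolution, so its inclusion is a quasi-isomorphism on $\alpha$-summands. The $\alpha$-component of $1_c$ is non-zero, which proves i).

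Each summand of $\hC^{-1}(D)$ has a single switch or crossing in homological degree $-1$. It therefore maps to at most two states, and these differ at one switch. We may assume that $y$ lies in one summand. Then $dy$ is a combination of elements $1_c$ from a single component of $\St(D)$. Hence $\eps^{\U}(dy)$ is either $0$ or $\eps(dy)$, which is also $0$.
\end{proof}

\begin{prop}\label{prop:top}
Let $D$ be a switch diagram.
\begin{enumerate}[i)]
\item For every $N\ge2$ and every field, $\dim H_N^{0,j(D)}(D;\F)$ is the number of components of $\St(D)$.
\item If $D$ represents a knot $K$, then for every separable $f$
$$2s_f(K)=2g_4(K)=1+b+p-\max_c|c|.$$
\end{enumerate}
\end{prop}
\begin{proof}
Extend $\F$ so that a separable $f$ exists. The group in i) is spanned by the $1_c$ with $c$ maximal. The relations among them are given by matrix entries of degree zero, so they do not depend on the values of the $a_i$. As in the last proof, they are spanned by relations which involve at most two adjacent states and are killed by $\eps$. Such a relation is a multiple of
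\begin{equation}\label{eq:rel}
\eps(1_{c'})\,1_c-\eps(1_c)\,1_{c'}.
\end{equation}
It remains to see that \eqref{eq:rel} is a relation for every edge $cc'$ of $\St(D)$.

Keep the switch at which $c$ and $c'$ differ, and resolve everything else as in $c$. This gives a subcomplex of $\hC(D)$. It is the shifted complex of a link obtained by closing $T$ without further crossings and adding split circles. The braid closure of $T$ is a Hopf link, and its four other closures are unlinks. By (F2), the lowest non-zero part of $H_N^{0,*}$ of this link has dimension one. So there is a relation between $1_c$ and $1_{c'}$, which proves i).

For $c$ maximal, $1_c$ is a cocycle of the least possible level, and it is not a coboundary by Lemma~\ref{lem:eps}. This gives the formula for $s_f$. For the genus, smooth the $p$ ordinary crossings and one crossing in each switch, as prescribed by $c$. These $b+p$ oriented band moves turn $K$ into an unlink with $|c|$ components. So $K$ bounds a connected surface of Euler characteristic $|c|-b-p$ in the 4-ball. The inequality $s_f\le g_4$ over $\mathbb C$ shows that this surface has minimal genus.
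\end{proof}

For example, the braid closure of $T^2$ has two maximal states, which are not adjacent. This recovers the corner group of rank two in the Khovanov homology of the $(3,3)$ torus link.

\subsection{Switch graphs}

We shall describe diagrams by an analogue of Tait graphs.

\begin{defn}
A {\em switch graph} is a finite set of vertices in the plane, together with topological triangles which meet the vertex set exactly in their corners and are otherwise disjoint. Each triangle has a distinguished corner, its {\em centre}. We write $(u;a,a')$ for a triangle with centre $u$.
\end{defn}

Thicken the vertices to black discs and put a switch in each triangle. Its three black boundary intervals are attached to the three discs. The intervals between the first two endpoints at the bottom and at the top of $T$ go to $a$ and $a'$, and the right side of $T$ goes to $u$. Oriented as the boundary of the black discs, the result is a switch diagram. From now on we call the triangles switches as well.

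The positions of a switch correspond to sets of edges in its triangle.
\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
Tangle & $E_1E_2$, $E_2E_1$ & $E_1$ & $E_2$ & $1$\\ \hline
Name & {\em choosing} $a$ or $a'$ & {\em empty} & {\em full} & {\em opposite}\\ \hline
Edges & $ua$ or $ua'$ & none & $ua$ and $ua'$ & $aa'$\\ \hline
Dimension & $0$ & $1$ & $1$ & $2$\\ \hline
\end{tabular}
\end{center}
A choice $c$ of positions thus gives a plane graph $\Gamma_c$, and the resolved diagram is the boundary of a neighbourhood of $\Gamma_c$. Suppose that $\Gamma_c$ has $V$ vertices and $e(c)$ edges, and write $\cyc$ for the first Betti number. Euler's formula gives
\begin{equation}\label{eq:euler}
|c|=V-e(c)+2\cyc(\Gamma_c).
\end{equation}
All states have the same number of edges, so the maximal states are those with the most cycles.

The {\em width} of a drawing is the largest number of points in which it meets a vertical line.

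\begin{lem}\label{lem:braid}
Let $D$ be the diagram of a switch graph, possibly with one switch replaced by its mirror image. In polynomial time one can find a braid word, on a number of strands bounded linearly in the width of $D$, whose plat closure $D'$ has the following properties.
\begin{enumerate}[i)]
\item $D'$ contains the switches of $D$ and some extra switches. Its other crossings are positive.
\item For all positions of the switches of $D$, and all positions of dimension zero of the extra switches, the numbers of circles in $D'$ and in $D$ differ by the same constant.
\item $D'$ is a knot.
\end{enumerate}
The ordinary closure, with alternately oriented strands, satisfies i) and ii). If no switch is mirrored, the word contains no $\tau_i^{-1}$.
\end{lem}
\begin{proof}
Rotate each switch into braid position, which adds at most a constant to the width, and cut $D$ into cups, caps and switches. Let $m$ be an even bound for the width. Pad each slice to $m$ strands by adjacent pairs of idle strands on one side. A cap is now accompanied by the birth of an idle pair, and a cup by the death of one. Each of these is a Temperley--Lieb diagram on $m$ strands, hence a product of the $E_i$. We get a word in the $E_i$ and in $T_i^{\pm1}$, where $T_i=\tau_i\tau_{i+1}\tau_i$. Its plat closure is $D$ together with some split circles, and its strands are alternately oriented.

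Put $E=E_1E_3\cdots E_{m-1}$. Prefix the word by $E$, and then by any number of factors $ET_{2i-1}$. Each factor adds a split piece with one switch, whose two states have equally many circles. The plat closure and the ordinary closure now agree up to split circles. Finally replace each $E_i$ by $\tau_i^2$. This consists of two positive crossings, and its oriented resolution is $E_i$ together with a circle. So i) and ii) hold.

The resulting braid permutes the odd strands by some $\pi$ and the even strands by some $\pi'$. The components of its plat closure correspond to the cycles of $\pi'^{-1}\pi$. The factors $ET_{2i-1}$ multiply $\pi$ by arbitrary adjacent transpositions, so we can arrange that there is only one cycle.
\end{proof}

\noindent If no switch is mirrored, $\St(D')$ is the product of $\St(D)$ with a cube. In particular the two graphs have equally many components.

\section{Reconfiguration}\label{sec:reconf}

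In this section we build switch graphs whose maximal states simulate a computation. No link homology is involved.

\subsection{Words and formulas}

Let $\Sigma$ be a finite alphabet and let $H\subset\Sigma^2$. A word is {\em admissible} if every pair of consecutive letters lies in $H$. Two admissible words are {\em equivalent} if one can be turned into the other by changing one letter at a time, through admissible words.

\begin{thm}[Wrochna \cite{Wr}]\label{thm:wr}
There are fixed $\Sigma$ and $H$ for which it is PSPACE-complete to decide whether two given admissible words of equal length are equivalent.
\end{thm}

For a Boolean formula $\Phi$, let $\Sol(\Phi)$ be the graph of its solutions, two being adjacent if they differ in one variable. Given admissible words $\sigma,\sigma'$ of length $\ell$, let $\Phi_0$ have variables $x_{i,a}$, $y_i$ and $y'_i$, for $1\le i\le\ell$ and $a\in\Sigma$, and the clauses
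\begin{gather*}
\bigvee_{a\in\Sigma} x_{i,a},\qquad \bar x_{i,a}\vee\bar x_{i+1,a'}\quad\text{for }(a,a')\notin H,\\
\bar y_i\vee y_{i+1},\qquad \bar y_i\vee x_{i,\sigma_i},\qquad
\bar y'_i\vee y'_{i+1},\qquad \bar y'_i\vee x_{i,\sigma'_i}.
\end{gather*}
Let $\Phi_1$ be obtained from $\Phi_0$ by adding two variables $t,t'$ and the clauses $t\vee t'$ and $\bar t\vee\bar t'\vee y_1\vee y'_1$.

\begin{lem}\label{lem:formula}
\begin{enumerate}[i)]
\item The words $\sigma,\sigma'$ are equivalent if and only if $\Sol(\Phi_0)$ contains a path from a solution with $y_1$ true to one with $y'_1$ true. In that case there is such a path along which $y_1$ and $y_1'$ are never both true.
\item Let $n_k$ be the number of components of $\Sol(\Phi_k)$. Then $2n_0-n_1$ equals $1$ if $\sigma,\sigma'$ are equivalent and $2$ otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
A solution of $\Phi_0$ gives non-empty sets $S_i=\{a: x_{i,a}\text{ is true}\}$. All words in $\prod S_i$ are admissible and equivalent to each other, and adjacent solutions give nested products. So each component of $\Sol(\Phi_0)$ determines an equivalence class.

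From any solution we can switch off $y_1,y_2,\dots$ and $y'_1,y'_2,\dots$ in this order, and then shrink the product to any one of its words. A change of letter is simulated by switching on the new letter and then switching off the old one. Hence components correspond bijectively to equivalence classes.

If $y_1$ is true, the product contains $\sigma$. Conversely, at the word $\sigma$ we can switch on $y_\ell,\dots,y_1$. The same holds for $y'_1$ and $\sigma'$, and i) follows. For ii), a component of $\Sol(\Phi_0)$ is covered by one component of $\Sol(\Phi_1)$ if $y_1\vee y_1'$ holds somewhere on it, and by two components otherwise.
\end{proof}

\subsection{Plane systems}

\begin{defn}
A {\em system} is a graph $G$ whose vertices are partitioned into cliques of size two or three, called {\em blocks}. Edges between different blocks are called {\em wires}. A {\em configuration} is an independent set containing one vertex from each block. Configurations form a graph $\Conf(G)$, two being adjacent if they differ in exactly one block.
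\end{defn}

A map between vertex sets of graphs is a {\em simulation} if it is onto, has connected fibres, sends adjacent vertices to equal or adjacent ones, and every edge of the target is the image of an edge. Simulations compose, they induce bijections on components, and paths can be lifted along them.

\begin{lem}\label{lem:system}
Let $\Phi$ be a conjunction of clauses, each consisting of at least two literals in distinct variables. In polynomial time one can construct a plane system $G$ with the following properties. It has a block $\{x,\bar x\}$ for each variable, its triangular blocks bound faces, and restriction to the variable blocks is a simulation $\Conf(G)\to\Sol(\Phi)$.

For $\Phi_0$ and $\Phi_1$, the system is connected and its width is bounded by an absolute constant. For $\Phi_0$, the vertices $\bar y_1$ and $\bar y'_1$ have no wires and lie to the left of everything else.
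\end{lem}
\begin{proof}
A {\em selector} with two ports is a block of size two, both vertices being ports. A selector with $k\ge3$ ports is a row of $k-2$ triangular blocks, consecutive ones joined by one wire, with no two of these wires sharing a vertex. Its ports are the remaining $k$ vertices.

Suppose that the ports are wired to the rest of a system, on which a configuration is fixed. Call a port {\em available} if its neighbours there are all unoccupied. A selector has fewer internal wires than blocks, so each of its configurations occupies a port. Conversely, let $u$ be an available port. Occupy $u$, and in every other block occupy the vertex leading towards $u$. This is a configuration, and any other configuration can be moved to it block by block, starting at $u$. So the extensions to the selector form a connected set, which is non-empty exactly when some port is available.

Start with the variable blocks and use selectors in three ways.
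\begin{enumerate}[i)]
\item For each clause add a selector with one port for each literal, wired to the negation of that literal. A port is available exactly when its literal is true.
\item To {\em subdivide} a wire, replace it by a selector with two ports, wired to its two ends.
\item Suppose that wires $u_1u_3$ and $u_2u_4$ cross, and that the $u_i$ lie in four distinct blocks. Replace the two wires by a selector with four ports, wired in order to the pairs $u_1u_2$, $u_2u_3$, $u_3u_4$ and $u_4u_1$. The $u_i$ and the ports form an octagon, and the selector can be drawn inside it without crossings. Some port is available exactly when neither $u_1,u_3$ nor $u_2,u_4$ are both occupied.
\end{enumerate}
In each case, two adjacent configurations satisfying the constraint have a common available port. So restriction is a simulation.

Draw the system given by i) with small blocks which no wire crosses. Subdivide until each crossing has four blocks of its own next to it, and then apply iii). This gives $G$.

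In $\Phi_0$ and $\Phi_1$ a clause involves only variables with indices $i$ and $i+1$, for some $i$, where $t,t'$ have index $1$. There are boundedly many variables and clauses for each $i$. Arranging them in columns by index gives a connected drawing of bounded width. The width stays bounded if we perform ii) and iii) in small discs with disjoint horizontal projections. In $\Phi_0$ the variables $y_1,y'_1$ occur only negated, so $\bar y_1,\bar y'_1$ have no wires and can be drawn leftmost.
\end{proof}

\subsection{The machine}

Take a system from Lemma~\ref{lem:system} and subdivide each wire three times. It becomes a {\em cable}: a path of seven edges whose six inner vertices form three blocks. From now on $G$ denotes the resulting system and $n$ its number of blocks. The conclusions of Lemma~\ref{lem:system} still hold.

We allow $G$ to come with a {\em wall}, which is an arc joining vertices of two different variable blocks and otherwise disjoint from $G$. The {\em regions} are the components of the complement of $G$ and the wall, except for the insides of the triangular blocks. The filled-in blocks and the wall do not separate the plane. So one can get from any region to any other by crossing cables only.

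\begin{defn}
The {\em machine} $M$ is the following switch graph. Its vertices are those of $G$, together with one {\em root} in each region. For each edge $uu'$ of $G$ it has a switch $(r;u,u')$, where $r$ is the root of an adjacent region. Along each cable these switches lie alternately on its two sides. In a state of $M$, a vertex of $G$ is {\em free} if no switch chooses it.
\end{defn}

If $G$ is connected and of bounded width, then the diagram of $M$ has bounded width too. Indeed, we can draw the disc of each root as a thin neighbourhood of an arc running along the boundary of its region.

Suppose that $M$ has $V$ vertices and $b$ switches, and put $\kappa=b-V+n+1$.

\begin{lem}\label{lem:machine}
\begin{enumerate}[i)]
\item Every state $c$ of $M$ has $\cyc(\Gamma_c)\le\kappa$. Equality holds exactly when the free vertices form a configuration. In that case all roots lie in one component of $\Gamma_c$, even after deleting any one edge.
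\item If $G$ has a configuration, then taking free vertices is a simulation $\St(M)\to\Conf(G)$.
\end{enumerate}
\end{lem}
\begin{proof}
The free vertices form an independent set, so each block contains at most one. The components of $\Gamma_c$ are the free vertices and the components containing roots.

An inner vertex of a cable which is chosen twice connects the roots on the two sides of the cable. Call a cable {\em broken} if it has no such vertex. The seven switches of a broken cable choose at least five inner vertices, so at least two of its blocks have no free vertex. If there are $\beta$ broken cables, we therefore have at most $n-2\beta$ free vertices and at most $\beta+1$ components containing roots. So $\Gamma_c$ has at most $n+1$ components, with equality exactly when there are $n$ free vertices. This proves the first two assertions of i).

In the case of equality, each cable has only three chosen inner vertices, and they receive at least five choices. At least two of them are chosen twice, which proves the last assertion of i).

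The maximal states over a configuration $I$ are those in which no switch chooses a vertex of $I$. They form a cube, so the fibre is connected. Adjacent maximal states clearly give equal or adjacent configurations. Suppose that $I$ and $I'$ are adjacent, with $u$ replaced by $u'$. Then $uu'$ is the only edge of $G$ with both ends in $I\cup I'$. Let all other switches choose vertices outside $I\cup I'$. The two choices on $uu'$ then give adjacent states over $I$ and $I'$.
\end{proof}

\section{Complexity}\label{sec:main}

We can now prove the main results. Throughout, $m$ is a sufficiently large absolute constant.

\begin{thm}\label{thm:hom}
Let $N\ge2$ and let $\F$ be a field. Computing $\dim H_N^{i,j}(K;\F)$ is PSPACE-hard under polynomial-time Turing reductions, even for knots $K$ given as plat closures of $m$-strand braids. For $N=2$ the same is true for closures of positive $m$-strand braids. These problems are PSPACE-complete if $\F=\Q$, or if $N=2$ and $\F$ is any prime field.
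\end{thm}
\begin{proof}
Given $\sigma,\sigma'$ as in Theorem~\ref{thm:wr}, build the machines of $\Phi_0$ and $\Phi_1$. Their diagrams have bounded width, so Lemma~\ref{lem:braid} turns them into knot diagrams $D_0,D_1$ which are plat closures of $m$-strand braids. Both formulas have solutions, so the largest number of cycles in a state of either machine is its number $\kappa$. By \eqref{eq:euler} we can therefore compute $j(D_k)$ in polynomial time. Proposition~\ref{prop:top} and Lemmas~\ref{lem:system} and~\ref{lem:machine} give
$$\dim H_N^{0,j(D_k)}(D_k;\F)=n_k,\qquad k=0,1.$$
By Lemma~\ref{lem:formula}, these two numbers decide whether $\sigma$ and $\sigma'$ are equivalent.

The same argument applies to the ordinary closures with alternately oriented strands. For $N=2$, passing to the coherent orientation only shifts the gradings, by amounts determined by the linking numbers. The braid words contain no $\tau_i^{-1}$, so they are positive up to mirror image, and mirroring dualizes the homology. The upper bounds are in Lemma~\ref{lem:upper}.
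\end{proof}

\begin{thm}\label{thm:genus}
Given a diagram of a knot $K$ and an integer $k$, it is NP-hard to decide whether $g_4(K)\le k$. The same holds with $s_f$ in place of $g_4$, for every $N\ge2$ and every separable $f$.
\end{thm}
\begin{proof}
Build the machine of an instance of 3-SAT and apply Lemma~\ref{lem:braid}, now with no bound on the width. By Lemmas~\ref{lem:system} and~\ref{lem:machine}, the upper bound $\kappa$ on the number of cycles is attained exactly when the instance is satisfiable. By \eqref{eq:euler} and Proposition~\ref{prop:top}, this happens exactly when $g_4=s_f$ attains a lower bound which we can compute in polynomial time.
\end{proof}

The Rasmussen invariant of a switch diagram depends only on the largest number of circles. To make it detect paths in $\St(M)$ we add one mirrored switch.

\begin{thm}\label{thm:s}
Let $\F$ be a prime field. Given a diagram of a knot $K$ and an integer $k$, it is PSPACE-complete to decide whether $s^{\F}(K)=k$. This holds under polynomial-time many-one reductions, and even for plat closures of $m$-strand braids.
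\end{thm}
\begin{proof}
By Lemma~\ref{lem:upper} we only have to prove hardness. Take $N=2$ and $f=x^2-x$.

\medskip\noindent{\em The knot.}
Let $G$ be the system of $\Phi_0$, and put $w=\bar y_1$ and $w'=\bar y'_1$. Draw $G$ with $w=(3,2)$ and $w'=(3,-2)$, and everything else further to the right. Add the vertices
$$g=(2,1),\quad h=(2,-1),\quad v=(1,2),\quad v'=(1,-2),\quad q=(1,0),\quad o=(0,0).$$
Use the path $wghw'$ as a wall and form the machine $M$, placing the root $r$ of the unbounded region at $(-2,0)$. Add the five switches
$$Z=(g;v,w),\quad Z'=(h;v',w'),\quad S=(r;v,v'),\quad P=(h;g,q),\quad Q=(h;q,o),$$
and one mirrored switch $(o;v,v')$, the {\em gate}. The straight segments from the centres to the other corners do not cross, if $hq$ is drawn twice in parallel. The two segments of each switch are consecutive at its centre. So they can be thickened to disjoint triangles, and the triangles of $M$ at $r$ can be routed around the outside.

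The diagram has bounded width. Let $K$ be the knot which Lemma~\ref{lem:braid} produces from it. We use Lemma~\ref{lem:switch} ii) at every switch and at the gate, and call the resulting complex $\hC(K)$. The extra switches of Lemma~\ref{lem:braid} are omitted from the notation. Whenever we write down an element $1_c$, they have dimension zero and the ordinary crossings have their oriented resolutions.

Let $c$ be a choice of positions for the switches and the gate. Define its {\em weight} by
$$\omega(c)=\cyc(\Gamma_c)-\#\{\text{full or opposite switches, not counting the gate}\}-\delta(c),$$
where $\delta(c)=1$ if the gate has an edge at $o$, and $\delta(c)=0$ otherwise. By \eqref{eq:euler} and Lemma~\ref{lem:switch},
$$\deg 1_c=\text{constant}-2\omega(c).$$
Indeed, for a switch, the dimension plus the number of edges is $3$ if it is full or opposite, and $1$ otherwise. For the gate, the number of edges minus the dimension is $2\delta(c)-1$.

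Let $j$ be the degree corresponding to weight $\kappa+1$. It can be computed in polynomial time. We show that $s^{\F}(K)=j+1$ if $\sigma$ and $\sigma'$ are equivalent, and $s^{\F}(K)>j+1$ otherwise.

Let $\Lambda_c$ be the graph on the nine vertices $r,w,w',g,h,v,v',q,o$ formed by the edges of the five new switches and the gate, together with an edge $rw$ if $M$ chooses $w$, and an edge $rw'$ if $M$ chooses $w'$. We only use it when the switches of $M$ at $w$ and $w'$ are neither full nor opposite. If $\Gamma^M_c$ is the part of $\Gamma_c$ in $M$, then
\begin{equation}\label{eq:split}
\cyc(\Gamma_c)\le\cyc(\Gamma^M_c)+\cyc(\Lambda_c),
\end{equation}
with equality if the roots are connected in $\Gamma_c^M$. The equality follows by contracting a tree. The inequality follows from it by adding bridges between the components of $\Gamma_c^M$ which contain roots.

\medskip\noindent{\em States of weight $\kappa+1$.}
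Let $D_v$, $D_{v'}$ and $D_\emptyset$ be the switch diagrams obtained from $K$ by letting the gate choose $v$, choose $v'$ or be empty. We give their complexes the degree shifts they have in $\hC(K)$.

Consider a state $c$ of $D_\emptyset$. Without the edge of $P$, the graph $\Lambda_c$ is a forest, so $\cyc(\Lambda_c)\le1$. By \eqref{eq:split} and Lemma~\ref{lem:machine} we get $\omega(c)\le\kappa+1$. Equality holds exactly when $c$ is maximal on $M$ and $\Lambda_c$ has a cycle. Such states exist, since $P$ and $Q$ can both choose $q$. Each maximal state of $D_\emptyset$ thus determines a solution of $\Phi_0$, and adjacent states determine equal or adjacent solutions.

Adding the edge $ov$ leaves the weight unchanged if $o$ and $v$ are already connected, and lowers it otherwise. So states of $D_v$ also have weight at most $\kappa+1$. Those of weight $\kappa+1$ are the maximal states of $D_\emptyset$ in which $o$ is connected to $v$.

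We claim that $y'_1$ is true in any such state. The switch $Q$ must choose $o$. So the cycle of $\Lambda_c$ consists of the edge $gh$ and a path from $g$ to $h$ through $r$. Suppose that $M$ does not choose $w'$. Then the path must be $gwrv'h$, so neither $Z$ nor $S$ chooses $v$, and $v$ is isolated. This is a contradiction. Hence $M$ chooses $w'$, so $w'$ is not free and $y'_1$ is true.

In the same way, states of $D_{v'}$ have weight at most $\kappa+1$, and $y_1$ is true in those of weight $\kappa+1$.

\medskip\noindent{\em The lower bound.}
For a root $\alpha$ of $f$, define $\hC_\alpha(K)$ as in Section~\ref{sec:switch}. Since $K$ is a knot, its homology is the sum of the homologies of the two complexes $\hC_\alpha(K)$. On $\alpha$-summands every saddle at a switch or at the gate is an isomorphism of one-dimensional spaces. This has two consequences.

First, the saddle $\hC_\alpha(D_v)\to\hC_\alpha(D_\emptyset)$ is an isomorphism of complexes. Second, the projection $\hC_\alpha(K)\to\hC_\alpha(D_v)$ is a quasi-isomorphism. Indeed, its kernel is filtered by complexes $\F\to\F^2\to\F$ with all entries non-zero, and these are exact.

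Let $z\in\hC^0(K)$ be a cocycle. Write $z_v\in\hC^0(D_v)$, $z_{v'}\in\hC^0(D_{v'})$ and $z_\emptyset\in\hC^{-1}(D_\emptyset)$ for three of its components. We have shown that
\begin{equation}\label{eq:nontriv}
z\text{ is not a coboundary}\iff\eps(z_v)\ne0\text{ for some root }\alpha.
\end{equation}
In that case $z_v\neq0$, so $z$ has level at least $j$. Hence $s^{\F}(K)\ge j+1$.

Suppose that such a $z$ has level $j$, and fix $\alpha$ as in \eqref{eq:nontriv}. Then $z_v$ and $z_{v'}$ are combinations of elements $1_c$ of weight $\kappa+1$. On these, the saddles $\psi,\psi'$ to $D_\emptyset$ merge two circles, so they send $1_c$ to $1_c$. The $D_\emptyset$-component of $dz=0$ reads
$$\psi(z_v)\pm\psi'(z_{v'})=\pm\, dz_\emptyset.$$
Let $\U$ be the union of those components of $\St(D_\emptyset)$ on which $y_1'$ is true somewhere. By the claim above, $\eps^{\U}(\psi z_v)=\eps(\psi z_v)$, and this is non-zero. By Lemma~\ref{lem:eps}, $\eps^{\U}(dz_\emptyset)=0$. Hence $\eps^{\U}(\psi'z_{v'})\ne0$, so $\U$ contains a state in which $y_1$ is true. By Lemma~\ref{lem:formula}, the words $\sigma$ and $\sigma'$ are equivalent.

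\medskip\noindent{\em A cocycle from a path.}
Conversely, suppose that the words are equivalent. Lift the path in Lemma~\ref{lem:formula} to $\St(M)$ and pass to a subpath. We get maximal states $c_0,\dots,c_L$ of $M$ such that, of the two vertices $w$ and $w'$, the state $c_0$ chooses only $w$, the state $c_L$ chooses only $w'$, and the others choose neither.

Choices of positions for the switches are the cells of a product $\mathcal X$ of bigons. We first make each step $c_ic_{i+1}$ into a 1-cell. Suppose that it changes the switch on the edge $uu'$ of $G$. Both states have $n$ free vertices, so either both or neither of $u,u'$ are chosen by other switches of $M$. In the first case make the switch full. This adds one cycle, by the last assertion of Lemma~\ref{lem:machine} i). In the second case make it empty, which removes a pendant edge. The second case always applies to the switches at $w$ and $w'$. In both cases $M$ contributes $\kappa$ to the weight and its roots stay connected.

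Next define a path $\mu$ in the positions of $M,S,Z,Z'$. It starts at the vertex $\mu_0$ where $M$ is in state $c_0$, the switch $Z$ chooses $w$, and $S$ and $Z'$ choose $v'$. It then makes the following moves, ending at a vertex $\mu_1$.
\begin{enumerate}[1)]
\item $Z$ goes from $w$ to $v$ through the empty position.
\item $M$ goes from $c_0$ to $c_1$.
\item $S$ goes from $v'$ to $v$ through the empty position.
\item $M$ goes from $c_1$ to $c_L$.
\item $Z'$ goes from $v'$ to $w'$ through the empty position.
\end{enumerate}
Let $\mu'$ be the same path, but using the full positions in moves 1) and 5). Then $\mu$ and $\mu'$ differ by the boundaries of two bigons $\B_Z$ and $\B_{Z'}$.

Let $\nu$ be the following path in the positions of $(P,Q)$. It goes from $\nu_0=(q,q)$ to $(g,q)$ with $P$ full, and then to $\nu_1=(g,o)$ with $Q$ empty. We assign a subcomplex of $\mathcal X$ to each position of the gate.
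\begin{center}
\begin{tabular}{|l|l|}
\hline
Gate & Subcomplex\\ \hline
chooses $v'$ & the vertex $\mu_0\times\nu_1$\\
chooses $v$ & the vertex $\mu_1\times\nu_1$\\
empty & the path $\gamma=(\mu_0\times\nu)\cup(\mu\times\nu_0)\cup(\mu_1\times\nu)$\\
full & the path $\gamma'=\mu'\times\nu_1$\\
opposite & $\Theta=(\mu'\times\nu)\cup(\B_Z\times\nu_0)\cup(\B_{Z'}\times\nu_0)$\\ \hline
\end{tabular}
\end{center}
Both paths join the two vertices, and their difference bounds a 2-chain in $\Theta$. So there is a chain map $\zeta\colon C_*(\B)\to C_*(\mathcal X)$ which sends the vertices of $\B$ to the two listed vertices, and each other cell to a chain in its subcomplex.

We check that every cell in the table, with the gate in the indicated position, has weight $\kappa+1$. Equality holds in \eqref{eq:split}, so we only have to count cycles in $\Lambda_c$.
\begin{itemize}
\item Let the gate be opposite, so that it contributes the edge $vv'$. Ignore $P$ and $Q$ at first. If $Z$ is full or opposite, there is exactly one cycle, namely $gwrv'v$ or $wrv'v$. The same holds for $Z'$, with the cycles $hw'rvv'$ and $w'rvv'$. On all other cells there is no cycle. On every cell of $\mu'$ the vertices $g$ and $h$ are connected. Now $P$ and $Q$ add one cycle at $\nu_0$. Over $\mu'$ they add one cycle on each cell of $\nu$, except that they add two when $P$ is full. So the weight is always $\kappa+1$.
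\item On $\gamma'$, with the gate opposite, $o$ is connected to $h$ and hence to $v$. Making the gate full therefore adds one cycle, which is compensated by $\delta$.
\item On $\gamma$, the edge $vv'$ lies on no cycle. Over $\mu_0$ it is the only edge at $v$, over $\mu_1$ it is the only edge at $v'$, and on $\mu\times\nu_0$ the only cycle is the double edge $hq$. So making the gate empty does not change the weight.
\item With the gate empty, $o$ is connected to $v'$ at $\mu_0\times\nu_1$ and to $v$ at $\mu_1\times\nu_1$. So adding the edge $ov'$, respectively $ov$, does not change the weight.
\end{itemize}

The family of pairs in the table is closed under passing to a face in $\mathcal X$, and under passing to a coface at the gate. These are exactly the changes made by the differential of $\hC(K)$. All members of the family have degree $j$, so each saddle involved lowers the number of circles by one. It therefore sends $1\otimes\dots\otimes1$ to $1\otimes\dots\otimes1$. Hence the elements $1_c$ of the family span a subcomplex of $\hC(K)$, which is isomorphic to the corresponding subcomplex of
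$$C_*(\mathcal X)\otimes C^*(\B)=\operatorname{Hom}\bigl(C_*(\B),C_*(\mathcal X)\bigr).$$
The chain map $\zeta$ is a cocycle of homological degree zero in this subcomplex. It gives a cocycle $z\in\hC^0(K)$ of level $j$ with $z_v=\pm1_{\mu_1\times\nu_1}$. By Lemma~\ref{lem:eps} and \eqref{eq:nontriv}, $z$ is not a coboundary. So $s^{\F}(K)=j+1$, and the theorem follows from Theorem~\ref{thm:wr}.
\end{proof}

\end{document}
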